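\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\E{\mathbb E}\def\Pr{\mathbb P}
\def\T{\mathcal T}\def\A{\mathcal A}\def\cO{\mathcal O}\def\cL{\mathcal L}
\def\fF{\mathfrak F}\def\fT{\mathfrak T}\def\fg{\mathfrak g}

\begin{document}

\centerline{\LARGE\bf Bi-infinite paths of Temperleyan forests}
\smallskip
\centerline{\LARGE\bf near the phase transition}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.} At non-zero slope, Temperley's bijection turns a periodic dimer measure into a forest containing bi-infinite paths. We find the scaling limit of these paths as the slope tends to zero, for every periodic planar graph with irreducible directed weights. If the random walk has a drift, the limit is the sine line ensemble. Otherwise it is a universal family of disjoint curves that are locally $SLE_2$. Both results come from a formula expressing the forest locally as a wired spanning tree weighted by a bounded determinant. Under a non-degeneracy condition, they extend to the boundary of every gaseous phase of a periodic bipartite dimer model.

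\section{Introduction}

Temperley's bijection, in the form of \cite{BP} and \cite{KPW}, relates the spanning trees of a weighted planar graph $G$ to the dimer configurations of its double graph. When $G$ is periodic, the ergodic dimer measures are indexed by a magnetic field $B$ (\cite{KOS}), and each gives a measure $\mu_B$ on spanning forests of $G$.

Sun (\cite{Sun}) finds a phase transition in this family. At zero slope the forest is one tree, under a condition on the Green's function. At non-zero slope it has infinitely many components. For symmetric weights these measures were constructed independently by Kenyon (\cite{Ken}). The components are organized around bi-infinite paths, which we call \emph{trunks}, and Section 7 of \cite{Sun} asks what these paths are.

Scaling limits are known on the connected side of the transition. Without drift, the branches converge to $SLE_2$ (\cite{Sch}, \cite{LSW}, \cite{YY}, \cite{BLR}), and a vanishing drift gives massive $SLE_2$ (\cite{BH}). On the other side, the theory of Pokrovsky and Talapov (\cite{PT}) predicts that the steps of a surface close to a facet behave as non-intersecting Brownian motions. Near a frozen phase the steps are directed determinantal paths, and this can be computed. Near a gaseous phase the trunks backtrack, and no finite window shows whether an edge belongs to one. The closest result is that of Chhita, Dauvergne and Finn (\cite{CDF}), following \cite{BCJ}. They prove finite-dimensional convergence of Temperleyan paths to the Airy line ensemble in the two-periodic Aztec diamond.

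In this paper we answer Sun's question near the transition, for general weights and with convergence as curves. Informal statements follow, and the precise ones are Theorems \ref{sine}, \ref{sle} and \ref{exponents}.

\begin{theorem}
Suppose that the walk on $G$ has a drift. When $B$ approaches any boundary point of the zero-slope region along a transversal ray, the rescaled trunks converge to the sine line ensemble, that is, to stationary infinite Dyson Brownian motion.
\end{theorem}

\begin{theorem}
Suppose that the walk has no drift. When $B\to0$ along a ray, the forest and its trunks have a joint scaling limit, which up to a linear map does not depend on $G$ or on the ray. Locally it has an explicit bounded density with respect to the continuum uniform spanning tree. Its trunks are disjoint bi-infinite curves of dimension $5/4$.
\end{theorem}

\begin{theorem}
At distance $\varepsilon$ from the zero-slope region along such a ray, the density of trunk vertices is of order $\varepsilon^{1/2}$ if there is a drift, and of order $\varepsilon^{3/4}$ for the uniform square grid.
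\end{theorem}

Theorem \ref{general} shows that a non-degenerate periodic bipartite dimer model is Temperleyan relative to each of its gaseous phases. Thus Theorem 1.1 describes liquid-gas transitions in general.

The main tool is Lemma \ref{tilt}. Together with a Fourier estimate, it bounds $\mu_B$ by a constant times the wired tree measure, on boxes as large as the distance between trunks. Wilson's algorithm then supplies the regularity of the paths.

\section{Definitions and Facts}
\subsection{Basic structures}

Let $G=(V,E)$ be a connected $\Z^2$-periodic planar graph with finite quotient. Each directed edge $e=(e^-,e^+)$ has a periodic weight $p(e)\ge0$. We normalize the weights leaving each vertex to have sum $1$, which does not change the measures. The resulting walk on $G$ is assumed irreducible. Its transition operator is $Q$, its Laplacian is $\Delta=I-Q$, and its stationary law on $V/\Z^2$ is $\pi(\cdot)$.

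For $\zeta\in\mathbb C^2$, let $Q(\zeta)$ be the matrix on $V/\Z^2$ in which $e$ has weight $p(e)e^{\zeta\cdot(e^+-e^-)}$, and let $P(\zeta)=\det(I-Q(\zeta))$. Let $\lambda(\zeta)$ be the Perron eigenvalue, continued analytically near $\R^2$. The \emph{drift} is $v=\nabla\lambda(0)$. The \emph{slope} is $s(B)=\nabla\mathcal R(B)$, where
$$\mathcal R(B)=\int_{[-\pi,\pi]^2}\log|P(B+i\theta)|\frac{d\theta}{4\pi^2}.$$
The zero-slope region is $\cO=\{B\in\R^2:\lambda(B)\le1\}$. It is a smooth convex body if $v\ne0$, and it is $\{0\}$ if $v=0$. We only use \emph{regular} fields, for which the zeros of $\theta\mapsto P(B+i\theta)$ are non-degenerate.

On the torus $G/(N\Z)^2$, choose one outgoing edge at each vertex so that no contractible cycle is formed. Call the result $F_N$, and mark a subset $\A_N$ of its cycles. Give the pair the weight
$$\prod_{e\in F_N}p(e)\prod_{\gamma\in\A_N}e^{B\cdot[\gamma]},$$
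where $[\gamma]$ is the displacement along $\gamma$, and let $Z_N(B)$ be the total weight. The law of $F_N$ is the image of the dimer measure (\cite[Section 3.2]{Sun}, with the field rotated by a quarter turn).

By \cite{KOS} and \cite[Section 3]{Sun}, $N^{-2}\log Z_N\to\mathcal R$, and $F_N$ converges to a forest $F$ with an ergodic translation-invariant law $\mu_B$. For edges with distinct starting points,
\begin{equation}\label{det}
\mu_B(e_1,\dots,e_k\in F)=\det\Big[p(e_i)\big(g(e_i^-,e_j^-)-g(e_i^+,e_j^-)\big)\Big]_{i,j},
\end{equation}
where
\begin{equation}\label{green}
g(z,y)=\int_{[-\pi,\pi]^2}e^{\zeta\cdot(z-y)}\,(I-Q(\zeta))^{-1}_{z,y}\,\frac{d\theta}{4\pi^2},\qquad\zeta=B+i\theta.
\end{equation}
Note that $\Delta g=g\Delta=I$.

The \emph{branch} of a vertex is the path that follows the outgoing edges from it. A \emph{root set} is a union of infinite connected subgraphs which the walk hits a.s. Its \emph{Wilson forest} is obtained by attaching loop-erased walks to it successively, in any order (\cite{Wil}). For finite $U\subset V$, the \emph{wired law} $\Pr_U$ is that of the Wilson forest rooted at $V\setminus U$. It is proportional to $\prod p(e)$.

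\subsection{Trunks}

Let $\T$ be the union of the bi-infinite directed paths of $F$. Each vertex of $\T$ has one successor and at least one predecessor in $\T$. By mass transport it has exactly one predecessor in $\T$. So these paths, the trunks, are disjoint.

For $B_0\in\partial\cO$, the Perron vector of $Q(B_0)$ multiplied by $e^{B_0\cdot y}$ is a positive harmonic function $h$. The \emph{Doob transform} $p^h(e)=p(e)h(e^+)/h(e^-)$ replaces $P(\zeta)$ and $\lambda(\zeta)$ by $P(B_0+\zeta)$ and $\lambda(B_0+\zeta)$.

\begin{prop}\label{trunks}
Let $B$ be regular with $s(B)\ne0$.
\begin{itemize}
\item[(a)] The expected sum of $e^+-e^-$ over the edges of $\T$ in a fundamental domain is $s(B)$.
\item[(b)] $\T$ is a root set, and given $\T$, the rest of $F$ is its Wilson forest.
\item[(c)] $\T$ has the same law for $(p,B)$ and for $(p^h,B-B_0)$.
\end{itemize}
\end{prop}
\begin{proof}
Take a subsequential local limit $(F,\A)$ of $(F_N,\A_N)$. Then $\A$ is a union of trunks. Its mean displacement per fundamental domain is $\lim N^{-2}\nabla\log Z_N(B)$, which equals $s(B)$ by convexity.

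We claim that a.s. either $\T=\A$ or there is only one trunk. Otherwise some fixed finite set $S$, which we may take strongly connected, meets with positive probability two trunks that are not both in $\A$.

On the torus we choose roots in $S$ as follows. If $S$ meets $\A_N$, the roots are the vertices of $S\cap\A_N$. If not, we take as the only root a vertex whose branch either never returns to $S$, or winds around the torus before its first return. Such a vertex exists: if all branches return, a cycle of $F_N$ meets $S$, and one of its excursions winds.

Replace the outgoing edges of the other vertices of $S$ by a forest of $S$ directed to the roots. This creates no contractible cycle and preserves $\A_N$. The map is boundedly many-to-one and changes the weight by a bounded factor. Hence, with probability bounded below uniformly in $n$, for large $N$ two paths of length $n$ merge in $S$. In the limit two trunks merge, which is impossible. This proves the claim.

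Since $s(B)\neq0$, the ergodic theorem for the successor map on $\A$ shows that with positive probability some trunk has non-zero speed. That trunk has zero density in the plane, so it is not the only one. By ergodicity of $\mu_B$ there are a.s. several trunks. Thus $\T=\A\ne\emptyset$, and (a) follows.

By translation invariance, the distance from $\T$ to an independent walk at time $n$ is tight. By irreducibility the walk hits $\T$ a.s. Given all its cycles, $F_N$ is generated by Wilson's algorithm. The union of these cycles converges to a set lying between $\A$ and $\T$, which gives (b).

By inclusion-exclusion, the total weight of the configurations with given $\A_N$ is
$$\prod_{\gamma\in\A_N}p(\gamma)e^{B\cdot[\gamma]}\ \sum_{\mathcal C}(-1)^{|\mathcal C|}\prod_{\gamma\in\mathcal C}p(\gamma).$$
Here $p(\gamma)=\prod_{e\in\gamma}p(e)$, and $\mathcal C$ runs over the families of disjoint contractible cycles avoiding $\A_N$. Since $p^h(\gamma)=p(\gamma)e^{B_0\cdot[\gamma]}$, we get (c).
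\end{proof}

We use one non-irreducible example. The \emph{north-east grid} is $\Z^2$ with weight $\frac12$ on the steps $(1,0)$ and $(0,1)$. For this graph $\T$ denotes the limit of $\A_N$. Formula \eqref{det} holds, and the edges off $\T$ are independent given $\T$. So they are generated by Wilson's algorithm, which needs no hitting assumption as there are no loops. Sections 3 and 4 apply to this graph without change.

\subsection{Scaling}

We choose a linear map $L$, an exponent $a$, a polynomial $\ell$ and a vector $b$.
\begin{itemize}
\item If $v=0$, take $L$ with $L\,\lambda''(0)L^{T}=I$. Let $a=1$ and $\ell(\zeta)=\frac12(\zeta_1^2+\zeta_2^2)$, and take any $b\ne0$.
\item If $v\ne0$, take $L=(t,x)$, where the linear forms $t,x$ satisfy $t(v)=1$, $x(v)=0$ and $\lambda''(0)[x,x]=1$. Let $a=2$, $\ell(\zeta)=\zeta_1+\frac12\zeta_2^2$ and $b=(\pi^2/2,0)$.
\end{itemize}
Set
$$S_\delta=\mathrm{diag}(\delta^a,\delta)L,\qquad \omega_\delta=|\det S_\delta|,\qquad B_\delta=S_\delta^Tb.$$
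Then $\lambda(S_\delta^T\zeta)=1+\delta^2\ell(\zeta)+O(\delta^3)$ locally uniformly. The image of the walk under $S_\delta$ converges to the diffusion with generator $\cL=\ell(\nabla)$. This is planar Brownian motion if $v=0$, and the graph of linear Brownian motion if $v\ne0$.

From now on, when we speak of distances, curves or functions on the plane, we identify a vertex $y$ with $S_\delta y$. Distances are measured with $\|w\|=\max(|w_1|^{1/a},|w_2|)$. The balls $D(w,r)$ are called \emph{boxes}, and $D_r=D(0,r)$. Constants $c,C$ do not depend on $\delta$, which is always small.

Curves are taken up to increasing reparametrization, with the uniform distance. We identify $F$ and $\T$ with the sets of compact curves that follow their directed paths. Closed sets of curves $\fF_n$ \emph{converge} to $\fF$ if, for each box, each $\varepsilon>0$ and $n$ large, every curve of either set lying in the box is within $\varepsilon$ of a curve of the other.

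\section{Green's function and change of measure}
\subsection{An identity on finite sets}

Let $D\subset U$ be finite sets of vertices, and let $\partial U$ be the outer vertex boundary of $U$. Let $\Delta_U$ be the restriction of $\Delta$ to $U\times U$, and let $\chi$ be a function on $U$ equal to $1$ on $D$. For $z\in\partial U$ define the row vector
$$\nu_z=\big(\chi\,g(z,\cdot)\big)\Delta_U.$$
Under $\Pr_U$, let $Y(y)\in\partial U$ be the end of the branch of $y$, and set
\begin{equation}\label{W}
W=\det(I+A),\qquad A(y,y')=\E_U[\nu_{Y(y)}(y')]-\nu_{Y(y)}(y'),\quad y,y'\in U.
\end{equation}

\begin{lemma}\label{tilt}
If $f$ depends only on the edges leaving the vertices of $D$, then $\mu_B(f)=\E_U[Wf]$.
\end{lemma}
\begin{proof}
We expand a determinant by rows, as in the matrix-tree theorem and \cite{For}. For a function $\varphi$ on $U\cup\partial U$, let $H\varphi$ be the harmonic extension of $\varphi|_{\partial U}$. Choose an edge $e_y$ leaving each $y\in U$, independently with law $p$. Consider the square matrix whose rows are the linear forms
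$$\varphi\mapsto\varphi(y)-\varphi(e_y^+)\quad(y\in U),\qquad
\varphi\mapsto\varphi(z)-\nu_z(\varphi-H\varphi)\quad(z\in\partial U),$$
and let $\mathcal D$ be its determinant.

If the edges form a cycle, the rows along it sum to zero, so $\mathcal D=0$. Otherwise the $U\times U$ block has determinant $1$, and the first group of rows vanishes exactly when $\varphi=\varphi\circ Y$. The Schur complement then has entries
$$1_{z=z'}+\sum_{y\in U}\nu_z(y)\big(\Pr_U(Y(y)=z')-1_{Y(y)=z'}\big).$$
Since $\det(I+MM')=\det(I+M'M)$, we get $\mathcal D=W$.

The mean of the row of $y$ is $\varphi\mapsto\Delta\varphi(y)$. For the mean matrix the Schur complement is the identity. So its determinant is $\det\Delta_U$, which is the probability that there is no cycle.

For $y\in D$, let $\varphi$ be column $y$ of the inverse of the mean matrix. Then $\varphi-H\varphi=\Delta_U^{-1}(\cdot,y)$, and on $\partial U$ we have $\varphi(z)=(\nu_z\Delta_U^{-1})(y)=g(z,y)$. Hence $\varphi=g(\cdot,y)$.

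Now prescribe edges $e_1,\dots,e_k$ at distinct vertices of $D$, and average over the other rows. By multilinearity and Cramer's rule, the expectation of $\mathcal D$ on this event is $\det\Delta_U$ times the right hand side of \eqref{det}. Dividing by $\det\Delta_U$ proves the lemma.
\end{proof}

The weight $W$ need not be positive. We only need it to be bounded and to converge.

\subsection{Asymptotics of the Green's function}

Define, as a Fourier transform of distributions,
$$\fg(w)=-\int_{\R^2}\frac{e^{(b+ik)\cdot w}}{\ell(b+ik)}\,\frac{dk}{4\pi^2}.$$
The denominator has exactly two zeros $\pm k_0$, both non-degenerate. For $v=0$ they are given by $k_0\perp b$ and $|k_0|=|b|$, and $\fg$ is Faddeev's Green's function. For $v\ne0$ we have $k_0=(0,\pi)$.

\begin{lemma}\label{asymp}
The field $B_\delta$ is regular and $|s(B_\delta)|\ge c\delta$. Uniformly for $z-y$ in a compact subset of $\R^2\setminus\{0\}$ and $y'$ adjacent to $y$,
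$$\frac{g(z,y)}{\pi(y)}=\frac{\omega_\delta}{\delta^2}\big(\fg(z-y)+o(1)\big),\qquad
\Big|\frac{g(z,y)}{\pi(y)}-\frac{g(z,y')}{\pi(y')}\Big|\le C\,\frac{\omega_\delta}{\delta}.$$
The function $e^{-b\cdot w}\fg(w)$ is smooth off $0$, and tends to zero at infinity together with its gradient.
\end{lemma}
\begin{proof}
By the maximum principle, $I-Q(i\theta)$ is invertible for $\theta\notin2\pi\Z^2$. So, after a smooth cutoff, the part of \eqref{green} away from $\theta=0$ is $O(\delta^{10})$.

Near $0$ we have $(I-Q(\zeta))^{-1}_{z,y}=q_{z,y}(\zeta)/(1-\lambda(\zeta))$, with $q$ analytic and $q_{z,y}(0)=\pi(y)$. Put $\theta=S_\delta^Tk$ and
$$d_\delta(k)=\delta^{-2}\big(1-\lambda(S_\delta^T(b+ik))\big).$$
On compact sets $d_\delta\to-\ell(b+ik)$ in $C^1$. Thus on a large compact set $d_\delta$ has exactly two zeros, which are non-degenerate and tend to $\pm k_0$, and $1/d_\delta$ converges in $L^1$.

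For $C\le\|k\|\le c/\delta$, the Taylor expansion of $\lambda$ gives $|d_\delta|\ge c\|k\|^2$ and $|\partial^\alpha d_\delta|\le C_\alpha\|k\|^{2-a\alpha_1-\alpha_2}$. Therefore
$$|\partial_k^\alpha(q_{z,y}/d_\delta)|\le C_\alpha\|k\|^{-2-a\alpha_1-\alpha_2}.$$
Use a smooth partition of unity into shells $\|k\|\asymp2^j$. By repeated integration by parts, the $j$th shell contributes $O(2^{-j}\omega_\delta/\delta^2)$. This proves the first estimate.

For the second, the numerator is replaced by an analytic function that vanishes at $\zeta=0$. All the bounds gain a factor $\delta(1+\|k\|)$. The same decomposition and the Riemann--Lebesgue lemma give the assertions on $\fg$.

We have also shown that $P(B_\delta+i\theta)$ has exactly two zeros $\pm\theta^*$, which are non-degenerate and satisfy $|\theta^*|\asymp\delta$. The derivative $\partial_1\mathcal R$ is the average over $\theta_2$ of the winding number of $P$ in $\theta_1$. This integer jumps by one at $\pm\theta^*_2$, so $\partial_1\mathcal R\in\Z\pm\theta^*_2/\pi$. Likewise $\partial_2\mathcal R\in\Z\pm\theta_1^*/\pi$. Hence $|s(B_\delta)|\ge c\delta$.
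\end{proof}

\subsection{Comparison with the wired law}

Let $U$ be a finite union of open boxes with disjoint closures, and let $\overline D\subset U$. As a vertex set, $U$ includes the finite components of its complement. Fix a smooth function $\chi$ with compact support in $U$, equal to $1$ near $\overline D$.

There is a periodic function $\kappa$ such that $y+\kappa(y)$ has mean increment $v$ at every vertex. For smooth $\varphi$, put $\varphi_\delta(y)=\varphi(y+S_\delta\kappa(y))$. Taylor's formula gives
\begin{equation}\label{corr}
\Delta\varphi_\delta(y)=-\delta^2\cL_y\varphi(y)+O(\delta^3),
\end{equation}
where the differential operators $\cL_y$ are periodic in $y$ and have $\pi$-average $\cL$. Define $\chi_\delta$ in the same way, but for the time-reversed walk, whose weights and Laplacian are denoted by $p^*$ and $\Delta^*$. We use $\chi_\delta$ in the definition of $\nu_z$.

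\begin{prop}\label{dom}
For $B=B_\delta$ we have $|\nu_z(y)|\le C\omega_\delta$. If $z_\delta\to z\in\partial U$, the signed measure $\nu_{z_\delta}$ converges weakly to the measure with density
$$n(z,\cdot)=-\cL^*\big[\chi\,\fg(z-\cdot)\big].$$
Moreover $|W|\le C$, so that $\mu_{B_\delta}\le C\,\Pr_U$ on events determined in $D$.
\end{prop}
\begin{proof}
The function $u=g(z,\cdot)/\pi$ is $\Delta^*$-harmonic in $U$. Hence
$$\frac{\nu_z(y)}{\pi(y)}=u(y)\Delta^*\chi_\delta(y)-\sum_{y'}p^*(y,y')\big(\chi_\delta(y')-\chi_\delta(y)\big)\big(u(y')-u(y)\big).$$
Both terms are $O(\omega_\delta)$ by Lemma \ref{asymp} and \eqref{corr}. By the same two facts,
$$\nu_{z_\delta}(\varphi_\delta)=\sum_y\chi_\delta(y)g(z_\delta,y)\Delta\varphi_\delta(y)\longrightarrow-\int\chi(w)\fg(z-w)\cL\varphi(w)\,dw.$$
Finally $U$ has $O(1/\omega_\delta)$ vertices. Expanding \eqref{W} in principal minors and using Hadamard's inequality gives $|W|\le\sum_kC^kk^{k/2}/k!$.
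\end{proof}

\section{Wilson's algorithm and the scaling limit}
\subsection{Two estimates for arbitrary root sets}

The first estimate is Schramm's finiteness argument (\cite{Sch}), arranged to cover both scalings.

\begin{lemma}\label{finite}
Let $D$ be bounded. There are deterministic sets $V_j$ of at most $C8^j$ vertices such that the following holds for the Wilson forest of every root set $R$. Outside an event of probability $C\exp(-c2^{j/2})$, every branch starting in $D$ meets $R$, or the branch of a vertex of $V_j$, before moving a distance $C2^{-j/2}$.

As $\delta\to0$, each $V_j$ converges to a finite set, which can be chosen to avoid $0$ and $\partial U$.
\end{lemma}
\begin{proof}
Start two independent copies of the limiting diffusion at $0$. With positive probability they pass on opposite sides of a fixed small box and then cross each other, all before leaving $D_1$. By the invariance principle, the same holds for two walks at any scale $r\ge C\delta$. By planarity, one of the two walks then meets any infinite connected subgraph that meets the small box.

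So there are $c,\varepsilon_0>0$ with the following property. If a root set meets every box of radius $\varepsilon_0r$ in $D(y,r)$, the walk from $y$ hits it before leaving $D(y,r)$ with probability at least $c$.

For $2^{-i}\ge\delta$, take a grid of mesh $2^{-ai}\times2^{-i}$, and let $V_i$ consist of the vertices nearest to its points within distance $10\cdot2^{-i/2}$ of $D$. For larger $i$, let $V_i$ be the set of all vertices of $D$. Run Wilson's algorithm from $V_j,V_{j+1},\dots$ in turn.

Given the branches up to $V_i$, a walk from a vertex of $V_{i+1}$ has $c2^{i/2}$ chances to hit them or $R$ before it moves a distance $2^{-i/2}$. It fails with probability at most $C\exp(-c2^{i/2})$. Summing the probabilities over the vertices and over $i\geq j$, and the distances over $i\ge j$, proves the lemma.
\end{proof}

\begin{lemma}\label{long}
For every $\varepsilon>0$ there is $\rho$ such that, for all $r\geq1$, small $\delta$ and every root set $R$, the following event has probability at most $\varepsilon$: a directed path of the Wilson forest goes from outside $D_{\rho r}$ to $D_r$ without meeting $R$.
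\end{lemma}
\begin{proof}
After rescaling, the path goes from $D_2\setminus D_1$ to $D_{1/\rho}$. We apply Lemma \ref{finite} with a large fixed $j$. It remains to show that the branch from a fixed point $w\ne0$ is unlikely to visit $D_{1/\rho}$ before $R$, when $\rho$ is large. If $v\ne0$, the walk itself is unlikely to visit $D_{1/\rho}$.

For $v=0$ we follow an argument of \cite[Section 4]{BLR}. In each dyadic annulus that it crosses, the walk makes a circuit around the origin with probability at least $c$. If $R$ meets $D_{1/\sqrt\rho}$, any such circuit outside that box hits $R$. The walk then reaches $D_{1/\rho}$ before $R$ with probability at most $C\rho^{-c}$.

If $R$ avoids $D_{1/\sqrt\rho}$, consider the boundaries of the dyadic boxes between $D_{1/\rho}$ and $D_{1/\sqrt\rho}$. Condition on the positions of the walk at its successive passages from one boundary to another. The pieces of the walk are then independent. By Harnack's inequality, each piece starting on an intermediate boundary still makes a circuit with probability at least $c$.

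So, with probability at least $1-C\rho^{-c}$, a circuit follows the last visit to $D_{1/\rho}$. This circuit meets the current loop-erasure before its first entrance to $D_{1/\rho}$, and all visits to that box are erased.
\end{proof}

\subsection{Convergence}

Under $\Pr_U$, the branches from finitely many points converge jointly as curves. For $v=0$ the limits are the $SLE_2$ branches of the continuum wired uniform spanning tree. This is \cite{LSW} for the square grid, and \cite{YY}, \cite{BLR} for irreducible planar graphs with an invariance principle and crossing estimates, which periodic graphs satisfy.

For $v\ne0$ the limits are coalescing Brownian graphs stopped on $\partial U$, that is, paths of the Brownian web (\cite{FINR}). Indeed, the limit of each walk is a simple curve, so the erased loops vanish. Two limiting graphs cross as soon as they meet, so by planarity the discrete branches merge there.

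In both cases, for $y,y'$ in a compact subset of $U$,
\begin{equation}\label{merge}
\Pr_U\big(Y(y)\ne Y(y')\big)\to0\qquad\text{as }\delta\to0\text{ and }\|y-y'\|\to0.
\end{equation}
For $v\neq0$ this follows from the crossing just described. For $v=0$ it holds because the walk from $y'$ surrounds $y$ with high probability.

By Lemma \ref{finite}, the arcs of finitely many branches approximate all the paths. So the wired forest converges in law to a compact set of curves $\fF^U$. We still write $Y$ for its exit map. Let $\mathfrak W$ be the Fredholm determinant $\det(I+\mathfrak A)$ of the bounded kernel
$$\mathfrak A(w,w')=\E\big[n(Y(w),w')\big]-n(Y(w),w'),\qquad w,w'\in U.$$

\begin{theorem}\label{limit}
Under $\mu_{B_\delta}$, the pair $(F,\T)$ converges in law to a pair $(\fF,\fT)$. For bounded $f$ depending only on the curves in an open set $D$ with $\overline D\subset U$,
\begin{equation}\label{density}
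\E f(\fF)=\E\big[\mathfrak W\,f(\fF^U)\big].
\end{equation}
The set $\fT$ consists of the curves that can be extended backwards in $\fF$ to arbitrarily distant starting points. In particular the limiting law depends only on $\ell$ and $b$.
\end{theorem}
\begin{proof}
Divide a compact neighborhood of the support of $\chi$ in $U$ into small cells $C_i$, with points $w_i\in C_i$. In \eqref{W}, replace $Y(y)$ by $Y(w_i)$ for $y\in C_i$. By \eqref{merge} and Proposition \ref{dom}, the expectation of $\sum_y\max_{y'}$ of the change in $A(y,y')$ is small. By Hadamard's inequality, the change in $W$ is small in $L^1$, uniformly in small $\delta$. The same holds for $\mathfrak W$.

After this replacement, $W$ is the determinant of the finite matrix
$$1_{i=j}+\E_U[\nu_{Y(w_i)}(C_j)]-\nu_{Y(w_i)}(C_j).$$
Its entries converge jointly with the branches, by Proposition \ref{dom}. So $(F,W)$ converges under $\Pr_U$ to $(\fF^U,\mathfrak W)$. Lemma \ref{tilt} and the bound on $W$ now give tightness and convergence of $F$ under $\mu_{B_\delta}$, and \eqref{density}.

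Since $\T\subset F$, the pair is tight. Let $(\fF,\fT')$ be a subsequential limit, realized as an a.s. limit. A piece of trunk can be extended backwards until it leaves any given box. By compactness $\fT'\subset\fT$.

Conversely, suppose that a curve of $\fT\setminus\fT'$ lies in $D_r$. For every $\rho$, it is a limit of final arcs of paths of $F$ that start outside $D_{\rho r}$. For small $\delta$ these arcs are not contained in $\T$. A path that meets $\T$ stays in $\T$, so these paths reach $D_r$ without meeting $\T$. By Proposition \ref{trunks}(b), Lemma \ref{long} and Fatou's lemma, this has probability zero.
\end{proof}

By Lemma \ref{finite}, a curve of $\fF^U$ that extends backwards to a point off itself is an arc of a branch from some $V_j$. So \eqref{density} transfers the almost sure properties of such arcs to the curves of $\fT$.

\section{Non-zero drift}

The \emph{sine line ensemble} is the stationary Dyson Brownian motion of density one with $\beta=2$ (\cite{Spo}, \cite{Osa}, \cite{KT}). It is a locally finite family of continuous functions $\dots<X_{-1}<X_0<X_1<\dots$ on $\R$. Its positions at finitely many times form the determinantal process with kernel
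\begin{equation}\label{K}
\int_{-\pi}^{\pi}e^{ik(x-x')-k^2(t'-t)/2}\frac{dk}{2\pi}-1_{t'>t}\,\frac{e^{-(x'-x)^2/(2(t'-t))}}{\sqrt{2\pi(t'-t)}}.
\end{equation}

\begin{theorem}\label{sine}
Suppose that the drift is non-zero. Let $B_0\in\partial\cO$ and $v_0=\nabla\lambda(B_0)$. Let $t,x$ be linear forms with $t(v_0)=1$, $x(v_0)=0$ and $\lambda''(B_0)[x,x]=1$. Under $\mu_B$ with $B=B_0+\frac12\pi^2\delta^2t$, the image of $\T$ by $(\delta^2t,\delta x)$ converges in law, as $\delta\to0$, to the set of arcs of the sine line ensemble.
\end{theorem}
\begin{proof}
By Proposition \ref{trunks}(c) we may suppose that $B_0=0$. By Theorem \ref{limit} the limit $\fT$ exists and is the same for all graphs. So we may compute it on the north-east grid, with $t=y_1+y_2$ and $x=y_1-y_2$.

On this graph the weight of $\A_N$ is $\prod_\gamma p(\gamma)e^{B\cdot[\gamma]}$. This is the honeycomb dimer model with Kasteleyn matrix $I-Q$, and a vertex is unmarked exactly when its diagonal entry is used. By \cite{KOS}, the vertices off $\T$ are determinantal with kernel $g$. Those of $\T$ therefore have kernel $I-g$.

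Here $Q(\eta t+ikx)=e^\eta\cos k$. Let $n=t(y'-y)$ and $m=x(y'-y)$, in lattice units. Integrating \eqref{green} in $\eta$ gives
$$(I-g)(y,y')=\int_{-k_\delta}^{k_\delta}e^{-ikm}(\cos k)^n\frac{dk}{\pi}-1_{n>0}\,Q^n(y,y'),\qquad \cos k_\delta=e^{-\pi^2\delta^2/2}.$$
We have $k_\delta\sim\pi\delta$, and the rescaled sites at a given time have spacing $2\delta$. For any finite set of times, this kernel divided by $2\delta$ converges locally uniformly to \eqref{K}.

The curves of $\fT$ are graphs of continuous functions of time. They extend in both directions out of every box, and those in a closed box form a compact set. Hence the time slices of $\fT$ vary continuously in the local Hausdorff sense, and they are the limits of the discrete slices.

The slices of the sine line ensemble are also continuous, and have the same finite-dimensional laws. So the two slice processes agree in law. As the lines are disjoint and locally finite, each curve of $\fT$ is an arc of one line, and its extensions cover that line.
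\end{proof}

\section{Zero drift}

We write $(\fF_b,\fT_b)$ for the limit in Theorem \ref{limit} when $v=0$.

\begin{theorem}\label{sle}
Suppose that the drift is zero, and let $b\neq0$. Under $\mu_{\delta L^Tb}$, the image of $(F,\T)$ by $\delta L$ converges in law to $(\fF_b,\fT_b)$. This law is given by \eqref{density} and does not depend on $G$. Moreover:
\begin{itemize}
\item[(a)] It is translation-invariant and mixing. For $r>0$ and $O$ orthogonal, $\fF_{rOb}$ has the law of $r^{-1}O\fF_b$.
\item[(b)] Almost surely, $\fT_b$ is the set of arcs of a non-empty, locally finite family of disjoint simple bi-infinite curves of Hausdorff dimension $5/4$.
\end{itemize}
\end{theorem}
\begin{proof}
The convergence is Theorem \ref{limit}, and translation invariance passes to the limit. Replacing $(\delta,L,b)$ by $(\delta/r,OL,rOb)$ leaves the field unchanged, which gives the scaling relation.

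For mixing, apply \eqref{density} to $U\cup(U+h)$ and let $h\to\infty$. The two wired trees are independent. By Lemma \ref{asymp}, the two off-diagonal blocks of $\mathfrak A$ are uniformly $o(e^{b\cdot h})$ and $o(e^{-b\cdot h})$. After conjugation both are $o(1)$. So $\mathfrak W$ is, up to a uniform $o(1)$, the product of the weights of the two boxes. This proves (a).

Call a \emph{step} a directed path stopped when it first reaches distance $1$ from its starting point. Let $M$ be the largest number of edge-disjoint steps of $F$ starting in $D_2$. Under the wired law in a large box, let $J$ be the first $j$ for which the conclusion of Lemma \ref{finite} holds and $C2^{-j/2}\le\frac14$.

Each step ends with an arc of a branch from $V_J$, whose endpoints are at distance at least $\frac12$. The number of disjoint such arcs on one branch is at most the corresponding number for the killed walk, which has an exponential tail. By Cauchy--Schwarz and Proposition \ref{dom},
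$$\mu_{B_\delta}(M^2)\le C\sum_j8^{2j}\,\Pr_U(J\ge j)^{1/2}\le C.$$

By Proposition \ref{trunks}(a) and Lemma \ref{asymp}, the mean displacement of $\T$ per unit of rescaled area has size $|S_\delta s(B_\delta)|/\omega_\delta\ge c$. Cut the trunks in $D_n$ into steps. The leftover pieces lie near $\partial D_n$, and contribute $o(n^2)$ as $n\to\infty$ with $\delta$ fixed. By translation invariance,
$$c\le\mu_{B_\delta}\big(M\,1_{\T\cap D_2\ne\emptyset}\big).$$
Cauchy--Schwarz now gives
\begin{equation}\label{hit}
\mu_{B_\delta}(\T\cap D_2\ne\emptyset)\ge c.
\end{equation}
So $\fT_b$ is non-empty with positive probability, and by mixing it is non-empty a.s.

Its curves extend in both directions, and the tightness of $M$ gives local finiteness. Arcs of branches of the continuum tree are simple and have dimension $5/4$ (\cite{Sch}, \cite{Bef}), so the same holds here.

It remains to see that disjoint pieces of trunk cannot touch at an interior point in the limit. By Proposition \ref{dom} and Lemma \ref{finite}, it suffices to check this for disjoint arcs of two given branches under $\Pr_U$. On a single branch, touching would contradict the simplicity of the limit. For two branches, the second walk in Wilson's algorithm hits the first branch within distance $o(1)$ of the place where it first comes $o(1)$-close to it, by the circuit estimate in Lemma \ref{long}. This reduces the question to a single branch.
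\end{proof}

\section{Phase diagram}
\subsection{Critical exponents}

Let $\Theta(B)$ be the expected number of trunk vertices in a fundamental domain.

\begin{theorem}\label{exponents}
In the setting of Theorem \ref{sine}, $\Theta(B_0+\varepsilon t)\asymp\varepsilon^{1/2}$ as $\varepsilon\downarrow0$. For the uniform square grid and $b\ne0$, $\Theta(\varepsilon b)\asymp\varepsilon^{3/4}$.
\end{theorem}
\begin{proof}
We may again take $B_0=0$. Let $\beta=2$ in the first case and $\beta=5/4$ in the second. A box has order $\delta^{-a-1}$ vertices, so we must show that $\T\cap D_4$ has on average order $\delta^{-\beta}$ vertices.

Under the wired law in a larger box, the length of a branch has $L^2$ norm $O(\delta^{-\beta})$. In the first case it is at most the exit time of the walk. In the second this is the exponential tail bound of \cite{BM}, with the growth estimate of \cite{Law}. The vertices of $D_4$ reached by paths from outside $D_5$ lie on the branches from $V_J$, with $J$ defined as above for $D_6$. Summing over $J$ and using Proposition \ref{dom} gives the upper bound.

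In the first case, Theorem \ref{sine} gives with probability at least $c$ a trunk that stays in $D_4$ for a unit of rescaled time. It has at least $c\delta^{-2}$ vertices there.

In the second case we use \cite[Section 2]{BCK}. In the uniform spanning tree of $\Z^2$, the probability that some path in $D_4$ has diameter at least $1$ and fewer than $\eta\delta^{-5/4}$ edges tends to $0$ with $\eta$, uniformly in $\delta$. This event is increasing, and the wired tree is stochastically smaller. So the same holds under $\Pr_U$, and hence under $\mu_{B_\delta}$. With \eqref{hit} this gives the lower bound.
\end{proof}

\subsection{General periodic dimer models}

Let $\Gamma$ be a periodic bipartite planar graph with positive weights and a real Kasteleyn matrix $K$. We suppose that its characteristic polynomial is irreducible, and that at no vertex are all the edge probabilities independent of the field. The second condition holds for the square and hexagonal lattices with any periodic weights, as their frozen phases show.

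The construction below is that of Kenyon and Sheffield (\cite{KS}), carried out with a real null vector. Their tiling then degenerates, but the Markov chain survives and is periodic.

\begin{theorem}\label{general}
For each gaseous region of $\Gamma$, there are a boundary point $B_0$ and an irreducible periodic planar graph $G$ with non-zero drift, such that the closed region is $B_0+\cO$. A local randomized rule, independent of $B$, maps the dimer measure with regular field $B$ to the measure $\mu_{B-B_0}$ on $G$. So Theorems \ref{sine} and \ref{exponents} apply at every boundary point of the region.
\end{theorem}
\begin{proof}
The boundary of the region is the image of a smooth real oval of the spectral curve (\cite{KOS}). Each point of the oval gives a real quasi-periodic function $f$ on black vertices with $\sum_uK(w,u)f(u)=0$ at every white vertex $w$. Suppose that $f(u)$ vanished for infinitely many of these points. Then the characteristic polynomial would divide all the cofactors at $u$, and the edge probabilities at $u$ would not depend on the field. So we can choose $B_0$ such that $f$ has no zero.

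Call a corner at a white vertex $w$ \emph{flat} if $K(w,u)f(u)$ has the same sign on its two edges. Every white vertex has at least two corners that are not flat. Around a face of degree $2k$ the product of the signs is $(-1)^{k+1}$, so the face has an odd number of flat corners. On the torus, Euler's formula gives
$$\#\text{white corners}=\#\text{edges}=2\,\#\text{white vertices}+\#\text{faces}.$$
Hence each white vertex has exactly two corners that are not flat, and each face has exactly one flat corner.

Use the gauge-equivalent weights $|K(w,u)f(u)|$. The edges at $w$ form two arcs of equal total weight. View the arcs as two subdivisions of one interval, drawn above and below it. Let $I_0,\dots,I_m$ be their common refinement.

Replace $w$ by a path $w_0,y_1,w_1,\dots,y_m,w_m$ with unit weights, where the $y_i$ are new black vertices. Join $w_i$, with weight $|I_i|$, to the old black vertices above and below $I_i$. Contracting the $y_i$ and merging parallel edges gives back $\Gamma$. So a dimer configuration of $\Gamma$ gives one of the new graph, by independent choices among parallel edges in proportion to their weights.

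Each old face now contains exactly one new black vertex, which comes from its flat corner. Join this vertex to the other white corners of the face by edges of weight zero. All faces become quadrilaterals, and each white vertex has four neighbors, alternately old and new. This is the double graph of a planar graph $G'$ whose vertices are the $y_i$.

Divide the weights at $w_i$ by $|I_i|$, and normalize the weights at each $y_i$ to have sum $1$. The dual edges now have weight $1$, and $G'$ has periodic transition probabilities. As $|f|$ is quasi-periodic, these gauge changes shift the field by $B_0$. Temperley's bijection gives \eqref{det} for $G'$ with field $B-B_0$. By \cite[Proposition 3.1]{Sun}, the polynomial $P$ of $G'$ is that of $\Gamma$, up to a monomial and a rescaling of the variables.

The polynomial $P$ factors over the communicating classes of the quotient chain, and the factor of each closed class vanishes at $0$. So there is one closed class, and its factor is $P$ up to a unit. Let $G$ be the lift of this class. Since $Q(\zeta)$ is block triangular, \eqref{det} restricts to the same formula on $G$.

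The oval is smooth, so the drift is non-zero. The set $\{\lambda<1\}$ is a component of the complement of the amoeba with $0$ on its boundary. It is therefore the given gaseous region shifted by $-B_0$, and it is bounded.

Consequently the displacements of the closed walks of the quotient lie in no closed half-plane. They form a finite-index subgroup of $\Z^2$, which preserves each strongly connected component of $G$. Two such components would cross in the plane, so $G$ is irreducible.
\end{proof}

\section{Remarks and open questions}

Our results concern the neighborhood of the transition. At a fixed non-zero slope the trunks have microscopic spacing, and their law depends on the graph.

For zero drift we describe the limit by the density \eqref{density}. In view of \cite{BLR}, we expect $\fF_b$ to consist of the $\kappa=2$ flow lines of a whole-plane Gaussian free field plus a linear function. We have not proved this. The exponent $3/4$ should hold for every graph without drift, and our proof lacks only the length estimates for loop-erased walk in that generality.

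Finally, one can let the drift and the field vanish at the same rate. We expect a family of limits which interpolates between Theorems \ref{sine} and \ref{sle}, with the massive $SLE_2$ tree of \cite{BH} on the connected side.

\end{document}
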